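# Arithmetic quantum unique ergodicity for all compact congruence locally symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Hecke–Laplace eigenfunctions equidistribute on every compact irreducible congruence locally symmetric space of non-compact type. There is no restriction on the group, on its rank, or on the direction of the spectral parameters. In particular, this settles the arithmetic case of the Rudnick–Sarnak conjecture for compact congruence hyperbolic manifolds of every dimension. On non-compact quotients we show that every non-degenerate arithmetic quantum limit is a multiple of Haar measure. The new ingredient is a $p$-adic inequality which prevents concentration along any proper reductive subgroup, however large.

## 1. Introduction

Let $\mathbf G$ be a connected, simply connected, $\mathbb Q$-almost simple group with Lie algebra $\mathfrak g$, and suppose $G=\mathbf G(\mathbb R)$ is non-compact. Let $K_\infty\subset G$ be maximal compact, let $K_f\subset\mathbf G(\mathbb A_f)$ be compact open, and put $\Gamma=\mathbf G(\mathbb Q)\cap K_f$. By strong approximation,
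$$X:=\Gamma\backslash G=\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A)/K_f .$$
Put $Y=X/K_\infty$, and write $dx$, $dy$ for the invariant probability measures. Connected congruence quotients of isogenous groups are covered by such spaces.

Fix an integral model of $\mathbf G$ away from finitely many primes. Fix also a set $\mathcal P$ of primes, of positive lower density, such that for $p\in\mathcal P$ the model is split semisimple over $\mathbb Z_p$ and $K_f=K_p\times K^p$ with $K_p=\mathbf G(\mathbb Z_p)$. Such sets exist by Chebotarev's theorem. A *Hecke eigenfunction* is a function in $L^2(X)$ that is an eigenfunction of the spherical Hecke algebra at every $p\in\mathcal P$.

**Theorem A.** *Suppose $Y$ is compact. Let $\psi_j\in L^2(Y)$ be normalized Hecke eigenfunctions that are Laplace eigenfunctions with eigenvalues tending to infinity. Then $|\psi_j|^2dy\to dy$ weakly. If $G$ has real rank one, their microlocal lifts converge to Liouville measure on $S^*Y$.*

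**Theorem B.** *Suppose $Y$ is non-compact. Let $\psi_j\in L^2(Y)$ be normalized Hecke eigenfunctions forming a non-degenerate sequence of Maass forms in the sense of [SV1]. Then every weak limit of $|\psi_j|^2dy$, or of the lifts to $X$ constructed in [SV1], is a multiple of the invariant measure.*

Non-degeneracy means that the limiting directions of the spectral parameters are regular. In rank one it is automatic.

Both theorems follow from a rigidity statement. Let $\mathcal M$ be the closure of
$$\{|\phi|^2dx:\ \phi\text{ a Hecke eigenfunction},\ \|\phi\|_2\le1\}$$
for convergence against $C_c(X)$. Call $\xi\in\mathfrak g_{\mathbb R}$ *generic* if it lies in the Lie algebra $\mathfrak a$ of a maximal $\mathbb R$-split torus and no non-zero element of the restricted root lattice vanishes on it.

**Theorem C.** *Let $0\ne\xi\in\mathfrak g_{\mathbb R}$, with $\operatorname{ad}\xi$ diagonalizable over $\mathbb R$. If $X$ is non-compact, assume that $\xi$ is generic. Then every $\mu\in\mathcal M$ invariant under $a=\exp\xi$ is a multiple of $dx$.*

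### Previous results

Quantum unique ergodicity was conjectured by Rudnick and Sarnak [RS]. Silberman and Venkatesh state the problem for general locally symmetric spaces in [SV1, Problems 1.5 and 1.9]. The main earlier results are as follows.

- Lindenstrauss [L] proved the arithmetic case for congruence surfaces, using [BL]. Soundararajan [So] excluded escape of mass.
- Silberman and Venkatesh [SV2] treated non-degenerate sequences for division algebras of prime degree. Anantharaman and Silberman [AS] found a Haar component in some higher rank cases.
- Shem-Tov and Silberman [SS1] treated forms of $\mathrm{SL}_2$ over number fields, including hyperbolic $3$-manifolds.
- In dimension $4$ they reduced the problem to concentration on totally geodesic hypersurfaces [SS2]. De Faveri and Shem-Tov [FS2] excluded this for Pitale lifts, and they mention work in progress with Marshall on general forms in that dimension. Large dimensions are described in [SS2] as completely open.

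Theorem A solves the arithmetic problem in the compact case, including degenerate sequences. Theorem B applies, for example, to $\mathrm{SL}_n(\mathbb Z)$, to $\mathrm{Sp}_{2n}(\mathbb Z)$, and to cusped congruence hyperbolic $n$-manifolds, for every $n$. With the non-escape theorem of [FS1], it gives equidistribution of all Hecke–Maass cusp forms on $\mathrm{SV}_2(\mathbb Z)\backslash\mathbb H^4$. For general non-compact $Y$, we do not exclude escape of mass or treat degenerate sequences.

### The method

We follow Lindenstrauss's strategy of combining Hecke operators with measure rigidity. The obstacle has been concentration near orbits of large subgroups $H$. Amplification, as in [Mar, SS2, FS2], estimates the restriction $\tau|_H$ of a Hecke operator by its $L^1$ norm, which is generally too big.

We instead diagonalize the Hecke algebra of $H$. On the component with character $\omega$ we use the operator $\tau-\omega(\tau|_H)$, with $\tau$ depending on $\omega$. Section 2 shows that a suitable $\tau$ always exists, using the unitarity of $\omega$ in an essential way. Sections 3 and 4 deduce non-concentration and positive entropy. Section 5 applies theorems of Einsiedler–Lindenstrauss and Ratner.

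## 2. The local inequality

Fix a split semisimple group scheme $\mathcal G$ over $\mathbb Z$, a split maximal torus $T$, and a subtorus $S\subset T$. Write $X_S\subset X_T$ for the cocharacter lattices, and $\Phi,W,\rho$ for the roots, Weyl group and half-sum of positive roots. Put $K_p=\mathcal G(\mathbb Z_p)$. For dominant $\lambda\in X_T$ put
$$\tau_\lambda=p^{-\langle\rho,\lambda\rangle}1_{K_p\lambda(p)K_p}.$$
Its adjoint is $\tau_{\lambda^*}$, where $\lambda^*=-w_0\lambda$.

Let $\mathcal H\subsetneq\mathcal G_{\mathbb Z_p}$ be a closed reductive subgroup scheme, with connected fibres, having $S$ as a maximal split torus. Put $H_p=\mathcal H(\mathbb Q_p)$ and $K_H=H_p\cap K_p$. Both $K_p$ and $K_H$ have volume one. Restriction of functions, $\tau\mapsto\tau|_H$, is a linear map between the two spherical Hecke algebras. A character of either algebra is *unitary* if its spherical function is positive definite.

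**Theorem 2.1.** *There are a finite set $\Lambda$ of dominant cocharacters and a number $p_0$, depending only on $(\mathcal G,S)$, with the following property. For every $p\ge p_0$, every such $\mathcal H$, and all unitary characters $\chi$ for $\mathcal G$ and $\omega$ for $\mathcal H$, some $\lambda\in\Lambda$ satisfies*
$$|\chi(\tau_\lambda)-\omega(\tau_\lambda|_H)|^2\ \ge\ p^{-1/2}\bigl(1+|\omega((\tau_\lambda\tau_\lambda^*)|_H)|\bigr).\tag{1}$$

### 2.1. Standard facts

For a reduced root system $\Psi$ and any integral weight $\nu$, let
$$\operatorname{ch}^\Psi_\nu=\sum_{w\in W_\Psi}w\Bigl(e^\nu\prod_{\gamma\in\Psi^+}(1-e^{-\gamma})^{-1}\Bigr)$$
be the Weyl character. Write $w_\gamma$ for the reflection in $\gamma$.

**(W1)** We have $\operatorname{ch}_0=1$, and $\operatorname{ch}_{w_\gamma\nu-\gamma}=-\operatorname{ch}_\nu$ for simple $\gamma$. The map $e^\nu\mapsto\operatorname{ch}_\nu$ is linear over the $W_\Psi$-invariants.

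**(W2)** Suppose $\nu$ and a linear functional $t$ are dominant. The terms $e^{\nu'}$ of $\operatorname{ch}^\Psi_\nu$ satisfy $\langle t,\nu'\rangle\le\langle t,\nu\rangle$. Those attaining equality sum to $\operatorname{ch}^{\Psi_t}_\nu$, where $\Psi_t=\Psi\cap\ker t$.

**(W3)** For a character $y$ of the lattice with values in a field of characteristic zero, $\nu\mapsto\operatorname{ch}_\nu(y)$ is an *exponential polynomial*: its translates span a finite-dimensional space. This follows from (W1). An exponential polynomial vanishing on arbitrarily large boxes vanishes identically.

Let $W_H$ be the relative Weyl group of $\mathcal H$, and $X_S^+$ the set of $H$-dominant cocharacters. Let $\rho_H$ be the half-sum of positive relative roots, with multiplicity. Define $\tau^H_\nu$ in the same way as $\tau_\lambda$. The next facts come from [Mac, C]. They also apply to $\mathcal G$ itself.

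**(S1)** The Cartan decomposition gives
$$\tau_\lambda|_H=\sum_{\nu\in W\lambda\cap X_S^+}p^{\langle\rho_H,\nu\rangle-\langle\rho,\lambda\rangle}\tau^H_\nu .$$

**(S2)** A character $\omega$ evaluates Satake transforms at a parameter $y\in\operatorname{Hom}(X_S,\mathbb C^\times)$, defined modulo $W_H$. Write $|y(\nu)|=p^{\langle t,\nu\rangle}$, choosing $t$ dominant. If $\omega$ is unitary, then $t$ lies in the convex hull of $W_H\rho_H$, and $\bar y^{-1}\in W_Hy$.

**(S3)** The Satake transform of $\tau^H_\nu$ is supported in the convex hull of $W_H\nu$. Its coefficients differ by $O_\nu(p^{-1})$ from those of $\operatorname{ch}^\Psi_\nu$. Here $\Psi\subset X_S$ is a reduced root system with Weyl group $W_H$, and it is the coroot system when $\mathcal H$ is split.

The estimate in (S3) follows from Macdonald's formula. Its normalizing constant is $1+O(p^{-1})$, and each rank-one factor is
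$$\frac{1-q^{-1}e^{-\gamma}}{1-e^{-\gamma}}\quad\text{or}\quad\frac{(1-q^{-2}e^{-\gamma/2})(1+q^{-1}e^{-\gamma/2})}{1-e^{-\gamma}},$$
with $q$ a power of $p$.

For fixed $S$ there are finitely many possibilities for $W_H,X_S^+,\rho_H,\Psi$. Indeed, the relative roots are restrictions of elements of $\Phi$, and the elements of $W_H$ are induced by elements of $W$. Finally, (S3) and triangularity give
$$\tau_\lambda\tau_\lambda^*=\sum_{\lambda'\le\lambda+\lambda^*}O_\lambda(1)\,\tau_{\lambda'}.\tag{2}$$

### 2.2. Two lemmas

The first is the spherical case of the known "fundamental parallelepiped" bound; see [JLLM]. We include the standard deformation proof.

**Lemma 2.2.** *If $\mathcal H$ is split and $\omega$ is unitary, then $\langle t,\beta^\vee\rangle\le1$ for every simple root $\beta$ of $\mathcal H$.*

*Proof.* Let $J$ be the set of simple roots satisfying the inequality, with Levi subgroup $M_J$ and Weyl group $W_J$. Let $\varpi$ be the sum of the fundamental weights outside $J$, and suppose $\varpi\neq0$. For $c\ge0$ put $y_c=y\,p^{c\varpi}$. Let $\sigma_c$ be the irreducible spherical representation of $M_J$ with parameter $y_c$, and let $\pi_c$ be its normalized parabolic induction to $H_p$.

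We claim that $\pi_c$ is irreducible. Its exponents, the characters in its normalized Jacquet module for the Borel subgroup, have the form $wy'$. Here $y'\in W_Jy_c$ is an exponent of $\sigma_c$, and $w$ has minimal length in $wW_J$. The stabilizer of $t+c\varpi$ lies in $W_J$, so $wy'\in W_Jy_c$ only when $w=1$. Thus the part of the $M_J$-Jacquet module with exponents in $W_Jy_c$ is the irreducible module $\sigma_c$.

It therefore suffices to show that every irreducible subquotient of $\pi_c$ has an exponent in $W_Jy_c$. It has some exponent $wy'$. If $w\ne1$, choose a simple root $\alpha$ with $w^{-1}\alpha<0$. The root $w^{-1}\alpha$ is outside $M_J$, so $|(wy')(\alpha^\vee)|<p^{-1}$. The corresponding principal series of the rank-one Levi subgroup is irreducible. Hence $w_\alpha wy'$ is also an exponent of the subquotient. Induction on the length of $w$ proves the claim.

Choose $w$ with $wy=\bar y^{-1}$. Then $wt=-t$, so $-w_0$ fixes $t$, preserves $J$, and $w\in w_0W_J$. Hence $w\varpi=-\varpi$ and $wy_c=\bar y_c^{-1}$. Every $\pi_c$ is therefore Hermitian.

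Let $\omega_c$ be its Hecke character. For a compact open subgroup $K'$, the Hermitian form $\omega_c(f_2^* * f_1)$ on $C_c(K'\backslash H_p/K_H)$ is continuous in $c$. Its rank is $\dim\pi_c^{K'}$. This is finite and independent of $c$, since $\sigma_c$ is an unramified twist of $\sigma_0$. The signature is therefore constant, and every $\omega_c$ is unitary. For large $c$ this contradicts (S2). ∎

**Lemma 2.3.** *Let $\Sigma$ be an irreducible reduced root system, with root lattice $Q$ and weight lattice $P$. Let $M\subsetneq\Sigma$ be the subsystem generated by some simple roots. Let $y$ be a character of $Q$ with values in a field of characteristic zero. Suppose that $F(\lambda)=\operatorname{ch}^M_\lambda(y)$ satisfies*
$$F(w_\gamma\lambda-\gamma)=-F(\lambda)\qquad(\lambda\in Q)$$
*for all simple $\gamma\in\Sigma$. Then $[W_\Sigma:W_M]\le[P:Q]$.*

*Proof.* We may assume the field is algebraically closed. Choose $0\ne\varpi\in Q$ fixed by $W_M$. By (W1), $F(\lambda+\varpi)=y(\varpi)F(\lambda)$. The sign rule then gives $F(\lambda+w\varpi)=y(\varpi)F(\lambda)$ for all $w\in W_\Sigma$.

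So $F$ is periodic under the vectors $w\varpi-\varpi$. These span a sublattice of finite index, because $\Sigma$ is irreducible. Write $F=\sum_{u\in\mathcal U}c_u\,u$, with $\mathcal U$ a finite set of characters and every $c_u\ne0$.

The set $\mathcal U$ is non-empty since $F(0)=1$, and it is $W_\Sigma$-stable by the sign rule. Linearity over invariants gives $f(u)=f(y)$ for every $u\in\mathcal U$ and every $W_M$-invariant $f$. Thus $\mathcal U\subset W_My$. It follows that $\mathcal U=W_\Sigma y=W_My$, so
$$[W_\Sigma:W_M]\le|\operatorname{Stab}(y)|.$$

If $u(\gamma)=1$ for some $u\in\mathcal U$ and simple $\gamma$, the sign rule gives $c_u=-c_u$. Hence $y(\gamma)\ne1$ for every root $\gamma$. Extend $y$ to a character $\tilde y$ of $P$. By Steinberg's theorem on centralizers in simply connected groups, $\operatorname{Stab}(\tilde y)$ is generated by the $w_\gamma$ with $\tilde y(\gamma)=1$, so it is trivial. Thus $w\mapsto w\tilde y$ injects $\operatorname{Stab}(y)$ into the set of $[P:Q]$ extensions of $y$. ∎

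### 2.3. Proof of Theorem 2.1

Suppose the theorem is false. There is then a sequence $(p_n,\mathcal H_n,\chi_n,\omega_n)$, with $p_n\to\infty$, such that for each fixed $\lambda$ inequality (1) fails for all large $n$. We may assume that $W_H,X_S^+,\rho_H,\Psi$ are constant.

Fix a non-principal ultrafilter, and take all limits along it. For a sequence with $|u_n|\le p_n^{O(1)}$ put
$$\deg u=\lim\log_{p_n}|u_n|\in[-\infty,\infty).$$
The quotient $k=\{\deg\le0\}/\{\deg<0\}$ is a field of characteristic zero. If $\deg u\le r$, let $[u]_r\in k$ be the class of $(p_n^{-r}u_n)$. From now on we omit the index $n$.

Let $x,y$ be the parameters of $\chi,\omega$. Let $s,t$ be the limits of their dominant real parts, which are bounded by (S2). Also by (S2), $\langle s,\lambda^*\rangle=\langle s,\lambda\rangle$. Define $k^\times$-valued characters and exponential polynomials by
$$x_0(\lambda)=[x(\lambda)]_{\langle s,\lambda\rangle},\qquad y_0(\nu)=[y(\nu)]_{\langle t,\nu\rangle},$$
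$$F_G(\lambda)=\operatorname{ch}^{\Phi^\vee_s}_\lambda(x_0),\qquad F_H(\nu)=\operatorname{ch}^{\Psi_t}_\nu(y_0).$$
By (S3) and (W2), for dominant arguments we have $\deg\chi(\tau_\lambda)\le\langle s,\lambda\rangle$, $\deg\omega(\tau_\nu^H)\le\langle t,\nu\rangle$, and
$$[\chi(\tau_\lambda)]_{\langle s,\lambda\rangle}=F_G(\lambda),\qquad[\omega(\tau^H_\nu)]_{\langle t,\nu\rangle}=F_H(\nu).$$

**Step 1: comparison of growth rates.** Write $\nu^+$ for the $G$-dominant conjugate of $\nu$. Let $r\ge0$ be least such that $\theta=s+r\rho$ satisfies
$$\langle t+\rho_H,\nu\rangle\le\langle\theta+\rho,\nu^+\rangle\qquad(\nu\in X_S^+).\tag{3}$$
The $G$-chambers cut the $H$-dominant cone into finitely many pointed rational cones, and both sides are linear on each. So $r$ exists, and if $r>0$ then equality holds for some $\nu\ne0$.

By (S1), $\deg\omega(\tau_\lambda|_H)\le\langle\theta,\lambda\rangle$. Since $\theta$ is dominant, (2) gives
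$$\deg\omega((\tau_\lambda\tau^*_\lambda)|_H)\le2\langle\theta,\lambda\rangle.$$
The failure of (1) now yields $\deg(\chi(\tau_\lambda)-\omega(\tau_\lambda|_H))\le\langle\theta,\lambda\rangle-\frac14$. Consequently
$$[\chi(\tau_\lambda)]_{\langle\theta,\lambda\rangle}=\sum_{\nu\in I(\lambda)}F_H(\nu),\tag{4}$$
where $I(\lambda)$ is the set of $\nu\in W\lambda\cap X_S^+$ attaining equality in (3).

Suppose $r>0$, and choose $\lambda\ne0$ with $I(\lambda)\neq\emptyset$. For integers $m\ge1$ we have $I(m\lambda)=mI(\lambda)$, and the left side of (4) vanishes at $m\lambda$. So the exponential polynomial $m\mapsto\sum_{\nu\in I(\lambda)}F_H(m\nu)$ vanishes identically. But its value at $0$ is $|I(\lambda)|\ne0$. Hence $r=0$, and the left side of (4) is $F_G(\lambda)$.

**Step 2: equality of growth rates.** Since $F_G(0)=1$, (W3) shows that $F_G(\lambda)\ne0$ for some dominant $\lambda$ outside any prescribed finite union of proper subspaces. For such $\lambda$ the set $I(\lambda)$ is non-empty. This forces $S=T$. Thus $\mathcal H$ is split, with root system $\Phi_H\subsetneq\Phi$.

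The positive system of $\mathcal G$ has been arbitrary so far. Choose it so that $t+\rho_H$ is dominant. Then $\Phi_H^+\subset\Phi^+$. For $\nu\in I(\lambda)$, (3) gives
$$\langle s+\rho,\lambda\rangle=\langle t+\rho_H,\nu\rangle\le\langle t+\rho_H,\lambda\rangle\le\langle s+\rho,\lambda\rangle.$$
Since $\lambda$ can be chosen outside any hyperplane,
$$t+\rho_H=s+\rho.\tag{5}$$
This functional is regular, so $I(\lambda)=\{\lambda\}$ for every dominant $\lambda$. By (4) and (W3), $F_G=F_H$ on all of $X_T$.

**Step 3: unitarity.** For a simple root $\beta$ of $\mathcal H$, equation (5) reads
$$\langle t,\beta^\vee\rangle+1=\langle s,\beta^\vee\rangle+\operatorname{ht}(\beta^\vee),\tag{6}$$
where the height is taken in $\Phi^\vee$. If $\langle t,\beta^\vee\rangle=0$, then $\beta^\vee$ is simple in $\Phi^\vee$ and orthogonal to $s$. So $\Psi_t$ is generated by some of the simple elements of $\Phi_s^\vee$.

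Suppose every simple root of $\mathcal H$ is simple for $\mathcal G$. Then some dominant $\varpi\ne0$ is orthogonal to $\Phi_H$. By (S2), $\langle t+\rho_H,\varpi\rangle=0$, contradicting (5).

So some simple $\beta$ has $\operatorname{ht}(\beta^\vee)\ge2$. Lemma 2.2 and (6) force
$$\beta^\vee=\gamma_1+\gamma_2,\qquad\langle s,\beta^\vee\rangle=0,\qquad\langle t,\beta^\vee\rangle=1,$$
with $\gamma_1,\gamma_2$ simple in $\Phi^\vee$. Let $\Sigma$ be the irreducible component of $\Phi^\vee_s$ containing them. Let $\ell\ge2$ be its rank, and put $M=\Sigma\cap\Psi_t$. Then $M\neq\Sigma$, since $\beta^\vee\notin M$.

On the root lattice $Q$ of $\Sigma$ we have $F_H(\lambda)=\operatorname{ch}^M_\lambda(y_0)$, while $F_G$ obeys the sign rule for $\Sigma$. Lemma 2.3 therefore gives $[W_\Sigma:W_M]\le[P:Q]$.

Every proper parabolic subgroup of $W_\Sigma$ has index at least $\ell+1$, because the orbit of a non-zero vector spans and sums to zero. There are two cases.

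- If $\Sigma$ is not simply laced, then $[P:Q]\le2<\ell+1$.
- If $\Sigma$ is simply laced, each $\gamma_i$ makes an acute angle with $\beta^\vee$. So neither is simple in $\Phi_H^\vee$, and neither lies in $M$. Hence $[W_\Sigma:W_M]\ge2(\ell+1)$, whereas $[P:Q]\le\ell+1$.

Both cases are contradictory. ∎

## 3. Mass spreads away from reductive subgroups

Fix a rational representation $V$ of $\mathbf G$, a lattice $V_{\mathbb Z}$, and a norm. For $v\in V_{\mathbb Z}$, let $\mathbf H_v$ be the identity component of $\operatorname{Stab}(v)$. At each $p\in\mathcal P$, identify our model of $\mathbf G$ with a fixed split group $\mathcal G$.

**Lemma 3.1.** *There are a constant $C$ and a finite set $\Lambda$, independent of $v$, with the following property. Suppose $\mathbf H_v$ is reductive and proper. Then $\operatorname{Stab}(v)$ has at most $C$ components. For all but $C\log(2+\|v\|)$ primes $p\in\mathcal P$, the group $\mathbf H_v$ extends to a closed reductive subgroup scheme over $\mathbb Z_p$ for which the conclusion of Theorem 2.1 holds with this $\Lambda$.*

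We call these primes *good*.

*Proof.* Consider the universal stabilizer over the affine space $V_{\mathbb Z[1/n_0]}$, for a suitable fixed $n_0$. Let $\mathcal Y$ be an integral closed subscheme whose generic point has characteristic zero. The generic stabilizer is smooth.

By spreading out, there is a non-empty open set $\mathcal Y_f=\{f\ne0\}$, with $f$ an integer polynomial, over which the following hold:

- the stabilizer is smooth and has boundedly many components;
- its identity component is an open and closed subgroup scheme;
- either all or none of the fibres of that subgroup scheme are reductive.

The last point uses openness of the reductive locus [SGA3, XIX.2.6]. By Noetherian induction, finitely many such sets cover $V_{\mathbb Q}$. If $v\in\mathcal Y_f(\mathbb Q)$ is integral, then $v\in\mathcal Y_f(\mathbb Z_p)$ whenever $p\nmid n_0f(v)$. This excludes $O(\log(2+\|v\|))$ primes.

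At the remaining primes, some $k\in K_p$ conjugates a maximal split torus of the subgroup scheme into $T$ [SGA3, XXVI.6.16]. Its image $S$ is the largest subtorus of $T$ fixing $kv$. It is determined by the set of weights occurring in $kv$, so there are finitely many possibilities. Take the union of the corresponding sets $\Lambda$, and discard the primes below the corresponding $p_0$. ∎

Fix such a $v$, and put $\mathbf H=\mathbf H_v$ and $\Omega=\mathbf H(\mathbb Q)\backslash\mathbf G(\mathbb A)$. This space covers $\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A)$. Functions and measures on $X$ lift to $K_f$-invariant ones on $\Omega$. We write $\tilde\mu$ for the lift of $\mu$, and take norms with respect to the lift of $dx$. For good $p$ put
$$\mathcal B_p=\bigcup_{\lambda\in\Lambda}K_p\lambda(p)K_p,\qquad D_0=\mathbf H(\mathbb A_f)K_f,\qquad D_p=D_0\mathcal B_p\smallsetminus D_0 .$$
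Let $\Omega_0,\Omega_p\subset\Omega$ be the images of $G\times D_0$ and $G\times D_p$. These sets are open and closed. They are pairwise disjoint, since membership in $D_0$ fails for an element of $D_p$ exactly at the place $p$.

**Proposition 3.2.** *Let $p$ be good and let $\chi$ be a unitary Hecke character at $p$. If $u$ is a measurable $K_f$-invariant function on $\Omega$ that is square-integrable on $\Omega_0$, then*
$$\|u\|^2_{\Omega_0}\le|\Lambda|\,p^{1/2}\Bigl(\|u\|_{\Omega_p}^2+\sum_{\lambda\in\Lambda}\|(\tau_\lambda-\chi(\tau_\lambda))u\|^2_{\Omega_0}\Bigr).$$

*Proof.* We may assume the right side is finite. Up to a constant factor in the norm, restriction identifies $\mathcal V=L^2(\Omega_0)^{K_f}$ with the vectors fixed by $K_f\cap\mathbf H(\mathbb A_f)$ in
$$L^2\bigl(\mathbf H(\mathbb Q)\backslash(G\times\mathbf H(\mathbb A_f))\bigr).$$
This is a unitary representation of $H_p$. So the spherical Hecke algebra of $H_p$ acts on $\mathcal V$ by commuting normal operators, and its spectrum consists of unitary characters $\omega$.

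Let $P_0$ denote restriction to $\Omega_0$. For $h\in\mathbf H(\mathbb A_f)$ and $g\in\mathbf G(\mathbb Q_p)$, we have $hg\in D_0$ exactly when $g\in H_pK_p$. Hence $P_0\tau P_0=\tau|_H$ on $\mathcal V$, for every spherical $\tau$.

Let $u_0,u_1$ be the restrictions of $u$ to $\Omega_0,\Omega_p$. The spectrum is covered by the sets $E_\lambda$ on which (1) holds. Choose $\lambda$ so that the spectral projection $u'=1_{E_\lambda}u_0$ satisfies $\|u'\|^2\ge\|u_0\|^2/|\Lambda|$. Put
$$\tau=\tau_\lambda,\qquad L=\chi(\tau)-\tau|_H,\qquad e=P_0(\chi(\tau)-\tau)u.$$
Then $Lu_0=P_0\tau u_1+e$.

Define $w=(1_{E_\lambda}/\bar L)u_0\in\mathcal V$ by the functional calculus. By (1) this multiplier is bounded, and
$$\|\tau^*w\|^2+\|w\|^2=\bigl\langle(1+(\tau\tau^*)|_H)w,w\bigr\rangle\le p^{1/2}\|u'\|^2 .$$
Therefore
$$\|u'\|^2=\langle Lu_0,w\rangle=\langle u_1,\tau^*w\rangle+\langle e,w\rangle\le p^{1/4}\|u'\|\,(\|u_1\|^2+\|e\|^2)^{1/2},$$
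which proves the proposition. ∎

## 4. Non-concentration and entropy

Fix $\xi,a,\mu$ as in Theorem C, with $\mu\ne0$, and write $\xi_g=\operatorname{Ad}(g)\xi$. A *rational parabolic* means the Lie algebra of a proper parabolic $\mathbb Q$-subgroup. If $X$ is compact there are none, and the steps that exclude them can be skipped.

We use two facts of Borel and Tits (see [BT]). The normalizer of a non-trivial unipotent $\mathbb Q$-subgroup lies in a proper parabolic $\mathbb Q$-subgroup. So does the centralizer of a non-trivial $\mathbb Q$-split torus.

**Lemma 4.1.** *Let $\xi$ be generic. There are a neighbourhood $\mathcal N$ of $\xi$ and $c>0$ with the following property. If $\zeta\in\mathcal N$ lies in a proper parabolic subalgebra of $\mathfrak g_{\mathbb R}$ with nilradical $\mathfrak n$, then $|\operatorname{tr}(\operatorname{ad}\zeta|_{\mathfrak n})|\ge c$, and $\operatorname{ad}\zeta$ has no common eigenvalue on $\mathfrak n$ and $\mathfrak g_{\mathbb R}/\mathfrak n$.*

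*Proof.* Since $\xi$ is regular in $\mathfrak a$, a parabolic subalgebra containing $\xi$ contains $\mathfrak a$. Its nilradical is then a sum of full restricted root spaces, and the sum of its roots is non-zero. Genericity gives both assertions for $\zeta=\xi$. They persist nearby because the space of parabolic subalgebras is compact. ∎

The minimal-dimension argument in the next proof follows [SS1].

**Proposition 4.2.** *For $\mu$-almost every $\Gamma g$, the vector $\xi_g$ lies in no proper subalgebra defined over $\mathbb Q$.*

*Proof.* Suppose $\xi_g$ lies in a rational parabolic with nilradical $\mathfrak n$. By Lemma 4.1, $\operatorname{Ad}(ga^m)^{-1}$ contracts a rational vector spanning $\bigwedge^{\rm top}\mathfrak n$ to zero, as $m\to+\infty$ or as $m\to-\infty$. So the orbit $\Gamma ga^m$ diverges in that direction. By Poincaré recurrence, such points form a null set.

Now suppose the proposition fails. Choose a proper rational subalgebra $\mathfrak w$ of least dimension for which $Z_{\mathfrak w}=\{g:\xi_g\in\mathfrak w_{\mathbb R}\}$ has positive measure. Its normalizer $\mathbf N$ is proper, because $\mathfrak g$ is $\mathbb Q$-simple. Since $\mathfrak w\subset\operatorname{Lie}\mathbf N$, the identity component $\mathbf H=\mathbf N^\circ$ lies in no proper parabolic $\mathbb Q$-subgroup. So $\mathbf H$ is reductive and has no non-trivial rational character. Hence $\mathbf H=\mathbf H_v$ for an integral vector $v$ spanning $\bigwedge^{\rm top}\mathfrak w$.

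Let $Z\subset\Omega$ be the image of $Z_{\mathfrak w}\times\mathbf G(\mathbb A_f)$. It is closed and $\mathbf G(\mathbb A_f)$-invariant, and $\tilde\mu(Z\cap\Omega_0)>0$.

If $g,\gamma g\in Z_{\mathfrak w}$ with $\gamma\in\mathbf G(\mathbb Q)\smallsetminus\mathbf N(\mathbb Q)$, then $\xi_g$ lies in the smaller algebra $\mathfrak w\cap\operatorname{Ad}(\gamma)^{-1}\mathfrak w$. By minimality, such $g$ form a null set. Off a null set, the map $Z\to\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A)$ is thus at most $[\mathbf N(\mathbb Q):\mathbf H(\mathbb Q)]$-to-one. In particular $\tilde\mu(Z)<\infty$.

Apply Proposition 3.2 to $u=f\phi$, where $f\in C_c(\Omega/K_f)$ is real and $\phi$ is a Hecke eigenfunction with character $\chi$ at $p$. We have
$$(\tau_\lambda-\chi(\tau_\lambda))u(z)=\int\tau_\lambda(g)\bigl(f(zg)-f(z)\bigr)\phi(zg)\,dg.$$
Cauchy–Schwarz and passage to the limit give
$$\int_{\Omega_0}f^2d\tilde\mu\le|\Lambda|p^{1/2}\int_{\Omega_p}f^2d\tilde\mu+C_p\int_{\mathcal B_p}\int_\Omega|f(z)-f(zg^{-1})|^2d\tilde\mu(z)\,dg,$$
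with $C_p$ independent of $f$.

By dominated convergence, this holds for indicators of compact $K_f$-invariant subsets of $Z$. Since $\tilde\mu(Z)<\infty$, it then holds for $f=1_Z$, for which the last term vanishes. Thus
$$\tilde\mu(Z\cap\Omega_p)\ge|\Lambda|^{-1}p^{-1/2}\,\tilde\mu(Z\cap\Omega_0).$$
Summing over the good primes contradicts $\tilde\mu(Z)<\infty$. ∎

Fix a bounded open neighbourhood $\mathcal O$ of $1$ in $G$, and define the open tubes
$$\mathcal T(g_0,\varepsilon)=\{g_0g:\ g\in\mathcal O,\ \|\xi_g-\xi\|<\varepsilon\}.$$
As in [BL, SV2], we bound their mass using many primes at once.

**Proposition 4.3.** *There are $h,\delta>0$ with the following property. Let $\mathcal C\subset G$ be compact, let $\varepsilon$ be sufficiently small in terms of $\mathcal C$, and put $m=\lfloor\delta\log(1/\varepsilon)\rfloor$. If $g_0\in\mathcal C$ and $g_0a^{m},g_0a^{-m}\in\Gamma\mathcal C$, then*
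$$\mu(\Gamma\mathcal T(g_0,\varepsilon))\le\varepsilon^h.$$

*Proof.* The tubes are open, so it suffices to prove the bound for $|\phi|^2dx$, uniformly over Hecke eigenfunctions with $\|\phi\|_2\le1$.

Put $N=\dim\mathfrak g$. Choose a lattice $\mathfrak g_{\mathbb Z}$ that is closed under brackets and whose adelic closure is $K_f$-stable. Apply Section 3 to $V=\mathfrak g^N$, padding shorter tuples with zeros. There is an integer $b\geq 1$, independent of $v=(v_i)$ and of the good prime $p$, such that
$$p^b\operatorname{Ad}(\gamma)^{-1}v_i\in\mathfrak g_{\mathbb Z}\qquad\bigl(\gamma\in\mathbf G(\mathbb Q)\cap(D_0\cup D_p)\bigr).\tag{7}$$
Put $b'=N(b+3)+1$ and $M=2b+b'+3$. The constants $\delta$ and $\kappa>0$ are chosen in Step 2, with $\kappa(M+2)^N\le\frac12$.

**Step 1: rational approximation.** We construct $R\in[\varepsilon^{-\kappa},\varepsilon^{-\kappa(M+2)^N}]$, vectors $v_1,\dots,v_d\in\mathfrak g_{\mathbb Z}$, and a real combination $\eta=\sum c_iv_i$ such that
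$$\|v_i\|\le R,\qquad\|\eta-\xi_{g_0}\|\le R\varepsilon,\tag{8}$$
and such that
$$\text{no }0\ne n\in\mathbb Z^d\text{ has both }\|n\|_\infty\le R^M\text{ and }\Bigl|\sum n_ic_i\Bigr|\le R^M\varepsilon.\tag{9}$$

Start with $R=\varepsilon^{-\kappa}$, a basis of $\mathfrak g_{\mathbb Z}$, and $\eta=\xi_{g_0}$. Suppose some $n$ violates (9), say with $n_d\ne0$. For $i<d$, replace $v_i$ by $n_dv_i-n_iv_d$ and $c_i$ by $c_i/n_d$. Drop $v_d$.

This changes $\eta$ by a vector of norm at most $R^{M+1}\varepsilon$, so (8) holds with $R^{M+2}$ in place of $R$. The process stops after at most $N$ steps. Since $R\varepsilon\le\varepsilon^{1/2}$, the final $\eta$ is non-zero. So $v=(v_i)\ne0$, and $\mathbf H=\mathbf H_v$ is proper.

**Step 2: no rational parabolic contains all the $v_i$.** Suppose one does, with nilradical $\mathfrak n$. Round the coefficients of $R^2\eta$ to integers. This gives an integral vector $v'$ in the parabolic, with $\operatorname{Ad}(g_0)^{-1}R^{-2}v'\in\mathcal N$.

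By Lemma 4.1, $\mathfrak n=\ker q(\operatorname{ad}v')$, where $q$ is the characteristic polynomial of $\operatorname{ad}v'$ on $\mathfrak n$. This polynomial has integer coefficients of size $R^{O(1)}$. By Cramer's rule, $\bigwedge^{\rm top}\mathfrak n$ contains an integral vector $z\ne0$ of norm $R^{O(1)}$.

By Lemma 4.1 again, $z$ is an eigenvector of $\operatorname{ad}\eta$ with real eigenvalue of absolute value at least $c$. Comparing $\eta$ with $\xi_{g_0}$ by (8), we get for one choice of sign
$$\|\operatorname{Ad}(g_0a^{\pm m})^{-1}z\|\ll_{\mathcal C}R^{O(1)}\bigl(e^{-cm}+e^{C_1m}\varepsilon\bigr),$$
where $C_1$ and the exponent $O(1)$ are independent of $\mathcal C$. Take $\delta=1/(2C_1)$, and then take $\kappa$ small enough that the right side tends to zero with $\varepsilon$. This contradicts $g_0a^{\pm m}\in\Gamma\mathcal C$.

The $v_i$ centralize the unipotent radical of $\mathbf H$. It follows that this radical is trivial, so $\mathbf H$ is reductive.

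**Step 3: bounded multiplicity.** Put
$$B=\{g\in G:\ \|\operatorname{Ad}(g)^{-1}v_i\|\le R^2\text{ for all }i,\ \ \|\operatorname{Ad}(g)^{-1}\eta-\xi\|\le R^2\varepsilon\}.$$
This set is left $\mathbf H(\mathbb R)$-invariant and contains $\mathcal T(g_0,\varepsilon)$. Let $D$ be the union of $D_0$ and the $D_p$ with $p\le R$ good. We claim that, for each $g\in G$, the elements $\gamma\in\mathbf G(\mathbb Q)\cap D$ with $\gamma g\in B$ lie in a single coset of $\operatorname{Stab}(v)(\mathbb Q)$.

Let $\gamma\in D_0\cup D_p$ be such an element. The lattice $\mathcal L=\operatorname{Ad}(g)^{-1}\mathfrak g_{\mathbb Z}$ has fixed covolume and is closed under brackets. By (7) it contains the vectors $v_i'=p^b\operatorname{Ad}(\gamma g)^{-1}v_i$, which have norm at most $R^{b+2}$.

We first show that its shortest non-zero vector has norm at least $R^{-b'}$. Otherwise its successive minima satisfy $\ell_j<R^{-1}$ and $\ell_{j+1}>R^{b+3}\ell_j$ for some $j$. The span of the first $j$ minimal vectors is then stable under every $\operatorname{ad}v_i'$.

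Every product of the adjoint operators of those $j$ short vectors has an integer trace of absolute value less than one, hence trace zero. So they generate a subalgebra of nilpotent elements. Conjugating by $\gamma g$ gives a non-zero rational unipotent subalgebra normalized by the $v_i$. This contradicts Step 2.

By transference, the dual lattice of $\mathcal L$ contains $N$ independent functionals of norm $O(R^{b'})$. Let $\gamma'\in D_0\cup D_{p'}$ be a second such element, and put
$$w_i=(pp')^b\bigl(\operatorname{Ad}(\gamma g)^{-1}v_i-\operatorname{Ad}(\gamma'g)^{-1}v_i\bigr)\in\mathcal L.$$
Then $\|w_i\|\le2R^{2b+2}$ and $\|\sum c_iw_i\|\le2R^{2b+2}\varepsilon$. Applying any of the $N$ functionals to $(w_i)$ gives an integer vector satisfying both inequalities in (9), so that vector is zero. Hence all $w_i=0$, which proves the claim.

**Step 4: summing over primes.** Let $u$ be the lift of $\phi$ to $\Omega$, multiplied by the indicator of $B$ in the real coordinate. By Step 3 and the bound on components in Lemma 3.1,
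$$\|u\|^2_{\Omega_0}+\sum_{p\le R\text{ good}}\|u\|^2_{\Omega_p}\le C.$$
The function $u$ satisfies the same Hecke equations as $\phi$. So Proposition 3.2 gives $\|u\|_{\Omega_0}^2\le|\Lambda|R^{1/2}\|u\|_{\Omega_p}^2$ for each of the $\gg R/\log R$ good primes up to $R$. Therefore
$$\int_{\Gamma\mathcal T(g_0,\varepsilon)}|\phi|^2dx\le\|u\|^2_{\Omega_0}\ll R^{-1/2}\log R.$$
Take $h=\kappa/3$. ∎

**Corollary 4.4.** *Let $\nu$ be the normalized restriction of $\mu$ to an $a$-invariant set of positive measure. Then the entropy $h_\nu(a)$ is positive.*

*Proof.* We use Mañé's return-time partition. Choose a compact $\mathcal C\subset G$ whose image $X_0\subset X$ has $\nu(X_0)\ge0.9$. Choose $r>0$ so that $\exp$ maps the ball $\{\|\zeta\|<r\}$ into $\mathcal O$, and $\zeta\mapsto x\exp\zeta$ is injective on that ball for all $x\in X_0$. Put $L=\|\operatorname{Ad}a^{-1}\|$.

Cut the set of points of $X_0$ with first return time $j$ into $O(L^{Nj})$ cells. Do this so that any two points of a cell differ by $\exp\zeta$ with $\|\zeta\|<rL^{-j}$. Add the cell $X\smallsetminus X_0$. Return times are integrable by Kac's lemma, so the resulting partition $\mathcal Q$ has finite entropy.

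Suppose $x,xa^n,xa^{-n}\in X_0$, and that $y$ has the same $\mathcal Q$-itinerary as $x$ during $[-n,n]$. Write $y=x\exp\zeta$ with $\|\zeta\|<r$. Injectivity at successive returns gives $\|\operatorname{Ad}(a^{\pm n})\zeta\|<r$. So $\zeta$ is exponentially close to the centralizer of $\xi$.

For large $n$, the itinerary cell of $x=\Gamma g_0$ therefore lies in $\Gamma\mathcal T(g_0,e^{-c_1n})$, for a fixed $c_1>0$. The points $x$ with $x,xa^{\pm n},xa^{\pm m}\in X_0$ have $\nu$-measure at least $\frac12$. By Proposition 4.3, their itinerary cells have measure $O(e^{-hc_1n})$. Hence $h_\nu(a)\ge hc_1/4$. ∎

## 5. Proof of Theorem C

Let $U=\{u\in G:a^{-n}ua^n\to1\text{ as }n\to+\infty\}$. Let $\mu_x^U$ be the leafwise measures along the orbits $u\mapsto xu$, considered up to scalars. We use the following standard facts [EL2, §§6–7], valid for any finite $a$-invariant measure.

- **(L1)** On a conull set, $\mu^U_{xa}=a^{-1}\mu_x^Ua$, and $\mu_x^U=u\,\mu^U_{xu}$ whenever both $x$ and $xu$ lie in the set.
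- **(L2)** Every $a$-invariant function is constant along $U$-orbits on a conull set (Hopf's argument). Conditioning on such a function, or using it as a density, preserves leafwise measures.
- **(L3)** The entropy is zero exactly when $\mu^U_x$ is a point mass almost everywhere. If it is almost never a point mass, $\mu$ is $U$-recurrent.
- **(L4)** If almost every $\mu_x^U$ is right-invariant under a fixed subgroup $I$, then $\mu$ is $I$-invariant.

We also need the general low entropy theorem. We state a weakened form of its two alternatives, non-transience and local alignment.

**Theorem (Einsiedler–Lindenstrauss [EL1, Theorem 1.4]; see also [EL3, §6]).** *Let $P\ne1$ be a connected subgroup of $U$ normalized by $a$. Let $\nu$ be an $a$-invariant, $P$-recurrent probability measure on $X$. Suppose that almost every $\nu_x^P$ has Zariski dense support in $P$. Then at least one of the following holds.*

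1. *Every conull set contains points $x$ and $xu$, with $1\ne u\in U$, such that $\nu^P_x=\nu^P_{xu}$.*
2. *There is a set of positive measure in which any two sufficiently close points $x,y$ with $\nu^P_x=\nu^P_y$ satisfy $y\in xZ_G(a)$.*

### 5.1. Hecke translates

The following two observations adapt those of [L].

**Recurrence.** Fix $p\in\mathcal P$. Exhaust $\mathbf G(\mathbb Q_p)$ by increasing symmetric compact $K_p$-bi-invariant sets $\mathcal E_n$, and let $S_n$ be the Hecke operator $1_{\mathcal E_n}$. Thus $S_nf(\Gamma g)$ is the sum of $f(\Gamma\gamma g)$ over a finite set of cosets $\Gamma\gamma\subset\mathbf G(\mathbb Q)$.

If a Hecke eigenfunction $\phi$ has spherical function $\varphi$, then $\int_{K_p}\phi(xkg)\,dk=\varphi(g)\phi(x)$. By Cauchy–Schwarz,
$$S_n|\phi|^2\ge|\phi|^2\int_{\mathcal E_n}|\varphi|^2.$$
No positive definite spherical function is square-integrable, since the spherical Plancherel measure has no atoms [Mac]. These functions form a compact family, so the increasing integrals diverge uniformly. Thus there are $C_n\to\infty$ with
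$$\mu(S_nf)\ge C_n\,\mu(f)\qquad\text{for all Borel }f\ge0.\tag{10}$$

**Invariance of leafwise measures.** Let $\gamma\in\mathbf G(\mathbb Q)$. The lift of $\mu$ to $G$ and its left translate by $\gamma^{-1}$ descend to finite $a$-invariant measures on $(\Gamma\cap\gamma^{-1}\Gamma\gamma)\backslash G$. Their densities with respect to their sum are $a$-invariant. By (L2), each has almost everywhere the same leafwise measures as the sum.

Since $\mathbf G(\mathbb Q)$ is countable, there is a conull set $X'$ such that
$$\mu^U_{\Gamma g}=\mu^U_{\Gamma\gamma g}\qquad\text{whenever }\gamma\in\mathbf G(\mathbb Q)\text{ and }\Gamma g,\Gamma\gamma g\in X'.\tag{11}$$
Shrink $X'$ so that (L1) and the conclusion of Proposition 4.2 hold on it.

### 5.2. Conditioning

Let $P_x$ be the smallest Zariski closed subgroup of $U$ supporting $\mu_x^U$. It is connected, and it is non-trivial almost everywhere by Corollary 4.4 and (L3). Let $I_x$ be the closed group of $u\in U$ whose left translation preserves $\mu^U_x$ up to a scalar.

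Poincaré recurrence has three standard consequences, valid for almost every $x$.

- The group $I_x$ is connected. Otherwise the distance from $1$ to its other components would tend to zero along the forward orbit.
- The scalars all equal one. Otherwise the derivative of the character they define would tend to infinity along that orbit.
- The groups $P_x$ and $I_x$ are normalized by $a$. Indeed, every $\operatorname{Ad}(a)$-orbit in a Grassmannian converges, so recurrent points are fixed.

Thus $x\mapsto(P_x,I_x)$ is $a$-invariant. Disintegrate $\mu$ over this function, and let $\nu$ be a typical conditional probability measure, with value $(P,I)$. It is $a$-invariant, it is carried by $X'$, and it has the same leafwise measures as $\mu$.

It also satisfies (10). To see this, let $E\subset X'$ be the preimage of a Borel set of pairs. By (11), no point of $X'\smallsetminus E$ has a Hecke translate in $E$. Hence
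$$C_n\,\mu(1_Ef)\le\mu(S_n(1_Ef))\le\mu(1_E\,S_nf).$$
Now vary $E$, and let $f$ run over a countable dense family of non-negative functions in $C_c(X)$.

It remains to show that $\nu=dx$.

### 5.3. The group $I$ is non-trivial

Suppose $I=1$. The measures $\nu_x^U$ are supported on $P$, so they are also the leafwise measures $\nu_x^P$. The low entropy theorem applies, and its first alternative is excluded by (L1).

By the second alternative and (11), there is a set $Q\subset X'$ of positive $\nu$-measure and small diameter with the following property. If $\Gamma g,\Gamma\gamma g\in Q$ with $\gamma\in\mathbf G(\mathbb Q)$, then $\Gamma\gamma g\in\Gamma gZ_G(a)$.

After changing $\gamma$ within $\Gamma\gamma$, it therefore fixes $\xi_g$. Its fixed subalgebra is rational, so $\gamma$ is central by Proposition 4.2. Hence $S_n1_Q$ is bounded by the order of the centre of $\mathbf G$, for every $n$. This contradicts (10) for $\nu$.

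### 5.4. Conclusion

For typical $x$ and $\nu_x^U$-almost every $u$, (L1) gives $I=I_{xu}=u^{-1}Iu$. So the support of $\nu_x^U$ normalizes the unimodular group $I$, and left $I$-invariance implies right $I$-invariance. By (L4), $\nu$ is $I$-invariant.

Let $\mathfrak l_g$ be the smallest rational subalgebra whose real points contain $\operatorname{Ad}(g)\operatorname{Lie}I$. The map $\Gamma g\mapsto\operatorname{Ad}(g)^{-1}\mathfrak l_{g,\mathbb R}$ is well defined and $a$-equivariant. By recurrence, its values are almost surely fixed by $\operatorname{Ad}(a)$. So $\xi_g$ lies in the normalizer of $\mathfrak l_g$, which is a rational subalgebra. By Proposition 4.2, $\mathfrak l_g$ is an ideal. Hence $\mathfrak l_g=\mathfrak g$ almost everywhere.

By Ratner's theorem [R], almost every $I$-ergodic component of $\nu$ is the invariant probability measure on a closed orbit $\Gamma gL$, with $L\supset I$ connected. We may take $g$ with $\mathfrak l_g=\mathfrak g$.

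By the Borel density theorem, the Zariski closure of the lattice $\Gamma\cap gLg^{-1}$ contains the unipotent group $gIg^{-1}$. This closure is defined over $\mathbb Q$, so it is $\mathbf G$. Thus $L$ is normal in $G$, and it contains a non-compact simple factor. By strong approximation, $\Gamma L$ is dense in $G$.

The closed orbit is therefore all of $X$, and its invariant probability measure is $dx$. Hence $\nu=dx$, and Theorem C follows. ∎

## 6. Proofs of Theorems A and B

*Proof of Theorem A.* We use a semiclassical version of the Hecke-equivariant lifts of [SV1, Si].

Write $\mathfrak g_{\mathbb R}=\mathfrak k\oplus\mathfrak p$. The metric on $Y$ comes from a non-degenerate invariant form on $\mathfrak g_{\mathbb R}$, which identifies $T^*X$ with $X\times\mathfrak g_{\mathbb R}$. Write the Laplace eigenvalue of $\psi_j$ as $h_j^{-2}$. As a function on the compact manifold $X$, $\psi_j$ is killed by $\mathfrak k$ and is an eigenfunction of the Casimir operator. So it is also an eigenfunction of an elliptic operator.

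By [Z, Chapter 5], every subsequence has a further subsequence with a semiclassical measure $m$. This is a probability measure on $X\times\{\xi\in\mathfrak p:\|\xi\|=1\}$, and it projects to $\lim|\psi_j|^2dx$. It is invariant under the Hamiltonian flow of the Casimir symbol, which is
$$(x,\xi)\mapsto(x\exp(t\xi),\xi).$$
Disintegrate $m=\int m_\xi\otimes\delta_\xi\,d\sigma(\xi)$. Almost every $m_\xi$ is invariant under $\exp\xi$.

Let $q$ be a polynomial in $\xi$. Quantize it by replacing each coordinate by $h_j/i$ times the corresponding left-invariant vector field, and symmetrizing. The resulting operator $q_j$ commutes with the Hecke operators, so $q_j\psi_j$ is a Hecke eigenfunction or zero. Moreover,
$$|q_j\psi_j|^2dx\ \longrightarrow\ \int|q(\xi)|^2\,m_\xi\,d\sigma(\xi).$$
When $\int|q|^2d\sigma=1$, the right side therefore lies in $\mathcal M$.

Polynomials are dense in $L^2(\sigma)$. So the average of $m_\xi$ over any set of positive $\sigma$-measure lies in $\mathcal M$. By martingale convergence, $m_\xi\in\mathcal M$ for almost every $\xi$.

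Theorem C gives $m_\xi=dx$. Thus $m=dx\otimes\sigma$, and $|\psi_j|^2dy\to dy$.

Finally, $m$ is $K_\infty$-invariant. In rank one, $K_\infty$ is transitive on the unit sphere of $\mathfrak p$. So $\sigma$ is uniform, and $m$ descends to Liouville measure on $S^*Y$. ∎

*Proof of Theorem B.* By [SV1, Theorem 1.6 and §5.1], after passing to a subsequence there are normalized Hecke eigenfunctions $\tilde\psi_j$ on $X$ with the following property. The limit of $|\tilde\psi_j|^2dx$ is invariant under $\exp\mathfrak a$, agrees with the limit of the microlocal lifts, and projects to the limit of $|\psi_j|^2dy$. This limit belongs to $\mathcal M$. Apply Theorem C with a generic $\xi\in\mathfrak a$. ∎
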